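\documentclass[letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\let\phi\varphi
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\CP{\C P}
\def\xt{\tilde x}
\def\Ahat{\hat A}
\def\Spinc{\mathrm{Spin}^{c}}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\RE}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Petrie's conjecture for groups of logarithmic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

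\begin{abstract}
  Petrie conjectured in 1972 that a smooth manifold homotopy equivalent to~\(\CP^{n}\)
  has the standard Pontryagin class if it admits a non-trivial circle action.
  Dessai and Wilking proved this for effective actions of tori of rank about~\(n/4\).
  We prove it for effective actions of compact connected Lie groups of rank at least~\(10\log_{2}n\),
  assuming only that the manifold has the integral cohomology ring of~\(\CP^{n}\).
  The proof combines a growth estimate for the Pontryagin classes,
  which comes from equivariant cohomology, with congruences satisfied by the \(\Ahat\)-class.
\end{abstract}

\maketitle

\section{Introduction}

Let \(G\) be a compact connected Lie group acting smoothly on a closed manifold~\(X\).
If the rational equivariant cohomology~\(H_{G}^{*}(X)\) is free over~\(H^{*}(BG)\),
then it can be read off from the points whose isotropy groups have corank at most one.
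For tori this is the Chang--Skjelbred lemma~\cite{ChangSkjelbred}.
Its exact range of validity was found by Allday--Franz--Puppe~\cite{AlldayFranzPuppe} for tori
and by Franz~\cite{Franz} for general~\(G\).
Since the equivariant Pontryagin classes lie in~\(H_{G}^{*}(X)\),
one expects the isotropy data to restrict the smooth structure of~\(X\).
The classical test case for this expectation is the following.

A \emph{cohomology~\(\CP^{n}\)} is a closed smooth manifold~\(X\) with
\begin{equation}
  H^{*}(X;\Z)=\Z[x]/(x^{n+1}), \qquad |x|=2 .
\end{equation}
For every action on such a manifold, \(H_{G}^{*}(X)\) is free.
We say that \(X\) has the \emph{standard Pontryagin class} if
\begin{equation}
  p(X)=(1+x^{2})^{n+1}.
\end{equation}
This is a strong condition: for each~\(n\ge4\) there are infinitely many manifolds
homotopy equivalent to~\(\CP^{n}\) with pairwise distinct Pontryagin classes~\cite{Hsiang}.
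Petrie~\cite{Petrie:1972} conjectured that a homotopy~\(\CP^{n}\)
with a non-trivial smooth circle action has the standard Pontryagin class.

The conjecture is known for~\(n=3\) by Dejter~\cite{Dejter} and for~\(n=4\) by James~\cite{James}.
It also holds if the fixed point set has at most four components,
by work of Wang~\cite{Wang}, Tsukada--Washiyama~\cite{TsukadaWashiyama} and Masuda~\cite{Masuda},
and if the action preserves an almost complex structure with first Chern class~\((n+1)x\),
by Hattori~\cite{Hattori}.
Without such additional hypotheses one has needed large groups.
Petrie~\cite{Petrie:1973} treated effective actions of tori of rank~\(r=n\).
The best result known to us is due to Dessai and Wilking~\cite{DessaiWilking},
who proved the conjecture for~\(2n<8r-4\).

In this paper we replace the linear bound on the rank by a logarithmic one.

\begin{theorem}
  \label{thm:main}
  Let \(X\) be a cohomology~\(\CP^{n}\) with~\(n\ge2\).
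  If a compact connected Lie group of rank
  \begin{equation*}
    r\ge 10\log_{2}n
  \end{equation*}
  acts smoothly and effectively on~\(X\), then \(X\) has the standard Pontryagin class.
\end{theorem}

No assumption is made on the fixed point set or on the isotropy groups.
For large~\(n\) the constant~\(10\) can be lowered to~\(3.4\), see Remark~\ref{rem:constant}.
The conjecture for circle actions is not settled by our method.

The linear group~\(PU(n+1)\) has dimension~\(n^{2}+2n\).
In comparison, the exotic projective spaces have very little symmetry:

\begin{corollary}
  \label{cor:main}
  Let \(n\ge3\).
  \begin{enumerate}
  \item If a cohomology~\(\CP^{n}\) does not have the standard Pontryagin class,
    then every compact Lie group acting smoothly and effectively on it
    has dimension less than~\(400\,(\log_{2}n)^{2}\).
  \item Up to diffeomorphism, only finitely many homotopy~\(\CP^{n}\)'s
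    admit an effective smooth action of a torus of rank at least~\(10\log_{2}n\).
  \end{enumerate}
\end{corollary}

Let us describe the proof.
We write \(S_{k}(X)\in H^{4k}(X)\) for the sum of the \(2k\)-th powers of the Pontryagin roots of~\(X\)
and define integers~\(\lambda_{k}\) by
\begin{equation}
  \label{eq:def-lambda}
  S_{k}(X)=(n+1-\lambda_{k})\,x^{2k} \qquad (2\le 2k\le n).
\end{equation}
The Pontryagin class is standard if and only if all~\(\lambda_{k}\) vanish.
Our first step is an estimate that holds for tori of any rank.

\begin{proposition}
  \label{thm:growth}
  Assume that a torus of rank~\(r\) acts smoothly and effectively on a cohomology~\(\CP^{n}\).
  Then \(r\le n\), and for~\(2\le 2k\le r\) we have
  \begin{equation*}
    |\lambda_{k}|\le 6n\,\Bigl(\frac{4}{\log 3}\Bigr)^{2k}.
  \end{equation*}
\end{proposition}

It is obtained by restricting the action to a circle, depending on~\(k\),
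whose weights contain an arithmetic progression of length~\(2k+1\) that spans almost their whole range.

What matters about the number~\(4/\log 3=3.64\ldots\) is that it is smaller than~\(6\).
The index theorem shows that the quotient of the \(\Ahat\)-classes of~\(X\) and~\(\CP^{n}\)
has integer coefficients as a series in~\(y=e^{x}+e^{-x}-2\).
A growth rate below~\(6\) forces the coefficients of its logarithmic derivative to decay exponentially.
Being integers, they vanish from about the \((\log_{2}n)\)-th one on, as far as the estimate reaches.
Congruences between the coefficients then show that \(\lambda_{1}\) has too many prime divisors to be non-zero.
The underlying principle is familiar from the work of \'E.~Borel and P\'olya on power series with integer coefficients.
We get:

\begin{proposition}
  \label{thm:p1}
  Under the assumptions of Theorem~\ref{thm:main} we have \(\lambda_{1}=0\), that is, \(p_{1}(X)=(n+1)x^{2}\).
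\end{proposition}

The remaining classes are controlled by the first one.

\begin{proposition}
  \label{thm:higher}
  Let \(X\) be a cohomology~\(\CP^{n}\) with~\(n\ge2\) and~\(\lambda_{1}=0\).
  If a torus of rank at least~\(2\) acts smoothly and effectively on~\(X\),
  then \(X\) has the standard Pontryagin class.
\end{proposition}

We claim no novelty for this last step.
The idea of passing from~\(p_{1}\) to the total Pontryagin class by means of elliptic genera
is due to Dessai~\cite{Dessai} and Dessai--Wilking~\cite{DessaiWilking},
and it rests on Liu's vanishing argument~\cite{Liu}.
We include a complete proof of the version we need.

\smallskip

Section~\ref{sec:prelim} recalls the equivariant cohomology of a cohomology~\(\CP^{n}\)
and Petrie's divisibility property of the isotropy weights.
The congruences for the \(\Ahat\)-class are derived in Section~\ref{sec:integrality}
and the growth estimate in Section~\ref{sec:growth}.
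We combine them in Section~\ref{sec:first} to determine~\(p_{1}(X)\).
In Section~\ref{sec:higher} we treat the higher classes, finish the proofs of the main results
and give two examples.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation and standing assumptions}

From now on, \(X\) denotes a cohomology~\(\CP^{n}\) with~\(n\ge2\),
oriented such that~\(\int_{X}x^{n}=1\).
We write \(L\) for the complex line bundle with first Chern class~\(x\).
All actions are smooth.
Cohomology has rational coefficients unless indicated otherwise, and \(\log\) is the natural logarithm.
We abbreviate
\begin{equation}
  s(v)=e^{v/2}-e^{-v/2},
\end{equation}
so that \(\Ahat\) is the multiplicative class associated with~\(v/s(v)\).

A compact connected Lie group acting effectively restricts to an effective action of a maximal torus.
It is therefore enough to consider tori.
We identify the character lattice of a torus~\(T\) with~\(H^{2}(BT;\Z)\).
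For the circle, \(\chi\) denotes the standard character and \(t\in H^{2}(BS^{1};\Z)\) the corresponding generator;
weights of circle actions are written as integers.

\subsection{Weights}

Let a torus~\(T\) of rank~\(r\) act on~\(X\).
Because \(H^{1}(X;\Z)=0\), the action lifts to~\(L\), see~\cite{HattoriYoshida}.
We choose a lift and write \(\xt\in H_{T}^{2}(X)\) for the equivariant first Chern class.
The following facts are well-known, compare~\cite[Sec.~VII.5]{Bredon}.

\begin{lemma}
  \label{thm:weights}
  There are characters~\(a_{0}\),~\dots,~\(a_{n}\) of~\(T\), unique up to order, such that
  \begin{equation*}
    H_{T}^{*}(X)=H^{*}(BT)[\xt]\Bigm/\prod_{j=0}^{n}(\xt-a_{j}).
  \end{equation*}
  We call them the \emph{weights} of the action. They have the following properties.
  \begin{enumerate}
  \item The components~\(F\) of~\(X^{T}\) correspond bijectively to the distinct weights~\(a_{F}\),
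    and \(\xt\) restricts to~\(x+a_{F}\) on~\(F\).
    If \(a_{F}\) has multiplicity~\(m\), then \(H^{*}(F)=\Q[x]/(x^{m})\) and~\(\dim F=2(m-1)\).
  \item The weights of the action induced by a homomorphism~\(S^{1}\to T\) are the pull-backs of the~\(a_{j}\).
  \item If the action is effective, then the affine span of the weights is all of~\(H^{2}(BT)\).
    In particular, \(r\le n\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  By the Leray--Hirsch theorem, \(H_{T}^{*}(X)=H^{*}(BT)[\xt]/(P)\) for a unique monic polynomial~\(P\) of degree~\(n+1\).
  Let \(\Bbbk\) be the fraction field of~\(H^{*}(BT)\).
  The localization theorem gives an isomorphism
  \begin{equation}
    \Bbbk[\xt]/(P)=\prod_{F}\Bbbk\otimes H^{*}(F)
  \end{equation}
  that sends \(\xt\) to the elements~\(x+a_{F}\), where \(a_{F}\) is the character by which \(T\) acts on~\(L|_{F}\).
  The factors on the right are local rings.
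  Hence the~\(a_{F}\) are distinct, \(P=\prod_{F}(\xt-a_{F})^{m_{F}}\) for some~\(m_{F}\ge1\), and \(H^{*}(F)=\Q[x]/(x^{m_{F}})\).
  As \(F\) is orientable, its dimension is~\(2(m_{F}-1)\).

  The second property follows from the uniqueness of~\(P\).
  If the affine span of the weights is a proper subspace, then all weights agree on some circle in~\(T\).
  By the first two properties, this circle has a fixed component of dimension~\(2n\), so it acts trivially.
\end{proof}

\subsection{Equivariant indices}
\label{sec:index}

The Steenrod squares on~\(H^{*}(X;\Z/2)\) are the same as for~\(\CP^{n}\).
By Wu's formula we get \(w_{2}(X)\equiv(n+1)x\), so \(X\) has a \(\Spinc\)-structure with determinant~\(L^{n+1}\).
According to the index theorem~\cite{AtiyahSinger},
\begin{equation}
  \label{eq:index}
  \int_{X}e^{(n+1)x/2}\,\Ahat(X)\ch(\xi)\in\Z
\end{equation}
for every virtual complex vector bundle~\(\xi\) over~\(X\).

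Now let a circle act on~\(X\), and let \(F\) be a fixed component.
We give its normal bundle the complex structure for which all weights are positive, and we orient \(F\) accordingly.
Let \(f_{j}+w_{j}t\) be the equivariant Chern roots of the normal bundle.
The positive integers~\(w_{j}\) are the \emph{normal weights} of~\(F\); there are at most \(n\) of them.
Let \(e_{i}\) be the Pontryagin roots of~\(F\).
We often substitute a complex number~\(z\) for~\(t\).
Functions of the nilpotent variables \(x\),~\(e_{i}\) and~\(f_{j}\) are defined by Taylor expansion.

For~\(\xi\in K_{S^{1}}(X)\) we set
\begin{equation}
  \label{eq:def-ind}
  \ind_{\xi}(z)=\sum_{F}\int_{F}e^{(n+1)(x+a_{F}z)/2}\,\ch(\xi|_{F})
  \prod_{i}\frac{e_{i}}{s(e_{i})}\prod_{j}\frac{1}{s(f_{j}+w_{j}z)},
\end{equation}
where \(\ch\) is the equivariant Chern character, evaluated at~\(t=z\).
The double cover of the circle acts on the \(\Spinc\)-structure,
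and \eqref{eq:def-ind} is the fixed point formula for the equivariant index of the Dirac operator twisted by~\(\xi\),
see~\cite{AtiyahSinger} and~\cite[Ch.~8]{BerlineGetzlerVergne}. Consequently:

\begin{proposition}
  \label{thm:index}
  The function~\(\ind_{\xi}(z)\) is a Laurent polynomial in~\(e^{z/2}\).
  Its value at~\(z=0\) is the integral in~\eqref{eq:index}.
\end{proposition}

The next lemma is due to Petrie~\cite{Petrie:1972}.

\begin{lemma}
  \label{thm:divide}
  Let a circle act on~\(X\), and let \(F\) be the fixed component with weight~\(a\).
  Every normal weight~\(w\) of~\(F\) divides some non-zero difference~\(a-a_{j}\).
  In particular, \(w\le\max_{j}|a-a_{j}|\).
\end{lemma}

\begin{proof}
  Let \(m\) be the multiplicity of~\(a\), and consider
  \begin{equation}
    \xi=(1-L^{-1}\chi^{a})^{m-1}\prod_{a_{j}\ne a}(1-L^{-1}\chi^{a_{j}}).
  \end{equation}
  On a component~\(F'\ne F\) whose weight has multiplicity~\(m'\),
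  the Chern character of~\(\xi\) contains the factor~\((1-e^{-x})^{m'}=0\).
  On~\(F\) it is a multiple of the top class~\(x^{m-1}\). Therefore
  \begin{equation}
    \ind_{\xi}(z)=\Bigl(\int_{F}x^{m-1}\Bigr)\,e^{(n+1)az/2}\;
    \frac{\prod_{a_{j}\ne a}\bigl(1-e^{(a_{j}-a)z}\bigr)}{\prod_{j}s(w_{j}z)},
  \end{equation}
  and the integral is non-zero.
  The denominator vanishes at~\(z=2\pi i/w\). By Proposition~\ref{thm:index}, so does the numerator.
\end{proof}

\section{Integrality}
\label{sec:integrality}

No group action is needed in this section. We compare \(X\) with~\(\CP^{n}\) by means of the class
\begin{equation}
  g=\Ahat(X)\,\Bigl(\frac{s(x)}{x}\Bigr)^{n+1}\in\Q[x]/(x^{n+1}).
\end{equation}
From the product formula~\(s(v)/v=\prod_{m\ge1}\bigl(1+(v/2\pi m)^{2}\bigr)\) and~\eqref{eq:def-lambda} we obtain
\begin{equation}
  \label{eq:log-g}
  \log g=\sum_{2\le 2k\le n}(-1)^{k-1}\,\frac{\zeta(2k)}{k}\,\lambda_{k}\Bigl(\frac{x}{2\pi}\Bigr)^{2k}.
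\end{equation}
Thus \(g=1\) if and only if all~\(\lambda_{k}\) vanish.
By Newton's identities and because \(H^{*}(X;\Z)\) is torsion-free,
this is equivalent to \(X\) having the standard Pontryagin class.

We use the coordinates
\begin{equation}
  u=1-e^{-x}
  \qquad\text{and}\qquad
  y=s(x)^{2}=\frac{u^{2}}{1-u}.
\end{equation}

\begin{lemma}
  \label{thm:residue}
  For any~\(f\in\C[[u]]\), the number \(\int_{X}e^{(n+1)x/2}\,\Ahat(X)\,f\)
  is the coefficient of~\(u^{n}\) in~\(gf/(1-u)\).
\end{lemma}

\begin{proof}
  We have \(e^{(n+1)x/2}\Ahat(X)=g\cdot(x/u)^{n+1}\).
  The integral therefore is the residue at the origin of
  \(gf\,dx/u^{n+1}=gf\,du/\bigl((1-u)u^{n+1}\bigr)\).
\end{proof}

Since \(g\) is even in~\(x\), there are unique rational numbers~\(\ell_{j}\) such that
\begin{equation}
  \label{eq:def-ell}
  \log g=\sum_{2\le 2j\le n}\frac{\ell_{j}}{j}\,y^{j}.
\end{equation}

\begin{proposition}
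  \label{thm:congruence}
  The numbers~\(\ell_{j}\) are integers. We have \(\ell_{1}=\lambda_{1}/24\), and
  \begin{equation*}
    \ell_{p}\equiv\ell_{1}\pmod p
  \end{equation*}
  for every prime~\(p\le n/2\).
\end{proposition}

\begin{proof}
  The formula for~\(\ell_{1}\) follows from~\eqref{eq:log-g}.

  For~\(0\le j\le n\), the series~\((1-u)u^{n-j}\) is the Chern character of~\(L^{-1}(1-L^{-1})^{n-j}\).
  By~\eqref{eq:index} and Lemma~\ref{thm:residue}, the coefficient of~\(u^{j}\) in~\(g\) is an integer.
  Write \(g=\sum_{0\le 2j\le n}g_{j}y^{j}\).
  As \(y\in u^{2}+u^{3}\Z[[u]]\), induction on~\(j\) shows that all~\(g_{j}\) are integers.

  Because \(g_{0}=1\), the polynomial~\(\sum_{j} g_{j}y^{j}\) factors as~\(\prod_{i}(1-\alpha_{i}y)\)
  with algebraic integers~\(\alpha_{i}\), and then \(\ell_{j}=-\sum_{i}\alpha_{i}^{j}\).
  Hence \(\ell_{j}\) is an integer.
  The congruence follows from \(\sum_{i}\alpha_{i}^{p}\equiv\bigl(\sum_{i}\alpha_{i}\bigr)^{p}\pmod p\)
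  and Fermat's little theorem.
\end{proof}

\section{The growth of the Pontryagin classes}
\label{sec:growth}

\subsection{Arithmetic progressions}

The number~\(\lambda_{k}\) will appear as the leading coefficient of a polynomial
that we can estimate only at the weights of a circle action.
This is useless if the weights cluster.
The following lemma avoids clustering. Its conclusion does not depend on the size of the given set.

\begin{lemma}
  \label{thm:progression}
  Let \(A\subset\Q^{r}\) be a finite set with affine span~\(\Q^{r}\), and let \(0\le N\le r\).
  There is an affine function~\(\phi\colon\Q^{r}\to\Q\) such that
  \begin{equation*}
    \{0,1,\dots,N\}\subset\phi(A)\subset[-1,N+1].
  \end{equation*}
\end{lemma}

\begin{proof}
  We use induction on~\(N\), starting with~\(\phi=0\) for~\(N=0\).

  Let \(N\ge1\), and let \(\phi\) be a solution for~\(N-1\).
  Choose \(b_{0}\),~\dots,~\(b_{N-1}\in A\) with~\(\phi(b_{i})=i\).
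  These points span an affine subspace of dimension less than~\(r\).
  Hence there is an affine function~\(\psi\) that vanishes at all~\(b_{i}\), but not on all of~\(A\).
  The set of all~\(c\in\R\) such that
  \begin{equation}
    (\phi+c\,\psi)(A)\subset[-1,N]
  \end{equation}
  contains \(0\), and it is a compact interval with rational endpoints.
  Let \(c\) be an endpoint.
  Then \(\phi'=\phi+c\,\psi\) takes one of the values \(-1\) and~\(N\) on~\(A\), and still \(\phi'(b_{i})=i\) for all~\(i\).
  If it takes the value~\(N\), then \(\phi'\) is a solution for~\(N\). Otherwise \(\phi'+1\) is.
\end{proof}

\subsection{The estimate}

\begin{proof}[Proof of Proposition~\ref{thm:growth}]
  We know from Lemma~\ref{thm:weights} that \(r\le n\).
  Set \(N=2k\), and apply Lemma~\ref{thm:progression} to the set of weights of the torus~\(T\).
  For a suitable positive integer~\(h\), the linear part of~\(h\phi\) is integral on the character lattice.
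  It then defines a homomorphism~\(S^{1}\to T\).
  Let \(a_{0}\),~\dots,~\(a_{n}\in\Z\) now denote the weights of the resulting circle action.
  By construction, there is an integer~\(b\) such that
  \begin{equation}
    \label{eq:spread}
    \{\,b+ih\mid 0\le i\le N\,\}\subset\{a_{0},\dots,a_{n}\}\subset[\,b-h,\;b+(N+1)h\,].
  \end{equation}

  Let \(S_{k}^{S^{1}}(X)\in H_{S^{1}}^{4k}(X)\) be the equivariant version of~\(S_{k}(X)\).
  Since \(N\le n\), there is a unique homogeneous polynomial~\(D\) of degree~\(N\) such that
  \begin{equation}
    D(\xt,t)=\sum_{j=0}^{n}(\xt-a_{j}t)^{N}-S_{k}^{S^{1}}(X)
  \end{equation}
  in~\(H_{S^{1}}^{*}(X)\).
  Restriction to~\(H^{*}(X)\) shows that the coefficient of~\(\xt^{N}\) in~\(D\) is~\(\lambda_{k}\).
  Restriction to a point in the fixed component with weight~\(a\) and normal weights~\(w_{j}\) gives
  \begin{equation}
    D(a,1)=\sum_{j=0}^{n}(a-a_{j})^{N}-\sum_{j}w_{j}^{N}.
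  \end{equation}
  Both sums have at most \(n\) non-zero terms.
  All terms are non-negative because \(N\) is even, and they are at most~\(\max_{j}|a-a_{j}|^{N}\) by Lemma~\ref{thm:divide}.
  Together with~\eqref{eq:spread} this implies
  \begin{equation}
    |D(b+ih,1)|\le n\,h^{N}\max(i+1,\,N-i+1)^{N}
    \qquad (0\le i\le N).
  \end{equation}

  The \(N\)-th finite difference of the polynomial~\(D(a,1)\) with step~\(h\) is
  \begin{equation}
    \sum_{i=0}^{N}(-1)^{N-i}\binom{N}{i}D(b+ih,1)=N!\,h^{N}\lambda_{k}.
  \end{equation}
  Using the symmetry~\(i\leftrightarrow N-i\), we get
  \begin{equation}
    |\lambda_{k}|\le 2n\sum_{i=0}^{N}\binom{N}{i}\frac{(i+1)^{N}}{N!}.
  \end{equation}
  Finally, the inequality~\(v^{N}/N!\le e^{v}\) for~\(v=(i+1)\log 3\) leads to
  \begin{equation*}
    |\lambda_{k}|\le\frac{2n}{(\log 3)^{N}}\sum_{i=0}^{N}\binom{N}{i}3^{i+1}
    =6n\,\Bigl(\frac{4}{\log 3}\Bigr)^{N}.
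    \qedhere
  \end{equation*}
\end{proof}

\section{The first Pontryagin class}
\label{sec:first}

Let a torus of rank~\(r\) act effectively on~\(X\), and set \(K=\lfloor r/2\rfloor\).
Note that \(K\le n/2\).

\begin{lemma}
  \label{thm:decay}
  For~\(1\le j\le K\) we have \(|\ell_{j}|\le 18\,n\,j\,2^{-j}\).
\end{lemma}

\begin{proof}
  The function~\(x^{2}=\bigl(2\arsinh(\sqrt y/2)\bigr)^{2}\) is holomorphic for~\(|y|<4\).
  The Taylor coefficients of~\(\arsinh\) agree up to sign with those of~\(\arcsin\), which are non-negative.
  For~\(|y|\le2\) we therefore have
  \begin{equation}
    |x|\le 2\arcsin(\sqrt2/2)=\pi/2.
  \end{equation}
  Let \(H(y)\) be the sum of the terms with~\(k\le K\) in~\eqref{eq:log-g}, considered as a holomorphic function of~\(y\).
  The omitted terms are divisible by~\(y^{K+1}\), so the \(j\)-th Taylor coefficient of~\(H\) is~\(\ell_{j}/j\) for~\(j\le K\).
  By Proposition~\ref{thm:growth}, we get for~\(|y|\le2\) that
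  \begin{equation}
    |H(y)|\le 6n\,\zeta(2)\sum_{k\ge1}\frac{1}{k\,(\log 3)^{2k}}
    =-\pi^{2}n\log\Bigl(1-\frac{1}{(\log 3)^{2}}\Bigr)<18\,n.
  \end{equation}
  The claim now follows from Cauchy's estimate.
\end{proof}

We also need an elementary fact about primes.

\begin{lemma}
  \label{thm:primes}
  For any integer~\(K\ge29\), the product of all primes~\(p\) with~\(K/2<p\le K\) is larger than~\(9\cdot2^{(2K+1)/10}\).
\end{lemma}

\begin{proof}
  For~\(K\le40\) the right-hand side is less than~\(2500\).
  The product is divisible by~\(17\cdot19\cdot23\) if~\(K\le33\) and by~\(23\cdot29\cdot31\) if~\(34\le K\le40\).

  For~\(K\ge41\) we use the following bounds of Rosser and Schoenfeld~\cite{RosserSchoenfeld}
  for Chebyshev's function~\(\theta(v)=\sum_{p\le v}\log p\):
  one has \(\theta(v)<1.01624\,v\) for~\(v>0\) and \(\theta(v)>v\,(1-1/\log v)\) for~\(v\ge41\).
  They give
  \begin{equation*}
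    \theta(K)-\theta(K/2)>0.222\,K>0.14\,K+2.3>\log\bigl(9\cdot2^{(2K+1)/10}\bigr).
    \qedhere
  \end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{thm:p1}]
  We restrict the action to a maximal torus.
  From~\(10\log_{2}n\le r\le n\) and~\(n\ge2\) we get \(n\ge59\), hence \(r\ge59\). Thus
  \begin{equation}
    K\ge29
    \qquad\text{and}\qquad
    n\le2^{(2K+1)/10}.
  \end{equation}
  Let \(K/2<j\le K\). Since \(v\,2^{-v}\) is decreasing for~\(v\ge2\), Lemma~\ref{thm:decay} gives
  \begin{equation}
    |\ell_{j}|\le 18\cdot2^{(2K+1)/10}\cdot\frac K2\cdot2^{-K/2}=9K\cdot2^{(1-3K)/10}<1.
  \end{equation}
  (The last expression is decreasing for~\(K\ge29\) and less than~\(0.7\) for~\(K=29\).)
  By Proposition~\ref{thm:congruence} we conclude that~\(\ell_{j}=0\),
  and that \(\ell_{1}\) is divisible by every prime~\(p\) with~\(K/2<p\le K\).
  The product of these primes is larger than~\(9n\) by Lemma~\ref{thm:primes},
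  whereas \(|\ell_{1}|\le9n\) by Lemma~\ref{thm:decay}.
  Hence \(\lambda_{1}=24\,\ell_{1}=0\).
\end{proof}

\begin{remark}
  \label{rem:constant}
  Fix \(\varepsilon>0\). For large~\(n\), Lemma~\ref{thm:decay} shows that \(\ell_{j}=0\) for~\((1+\varepsilon)\log_{2}n\le j\le K\).
  By the prime number theorem, the product of the primes in this range exceeds~\(9n\)
  as soon as \(K\ge(1+\log2+2\varepsilon)\log_{2}n\) and \(n\) is large.
  For large~\(n\), the constant~\(10\) in Proposition~\ref{thm:p1} and Theorem~\ref{thm:main}
  can therefore be replaced by any number greater than~\(2+2\log2=3.38\ldots\)
\end{remark}

\section{The higher Pontryagin classes}
\label{sec:higher}

In Sections~\ref{sec:circle} and~\ref{sec:vanishing} we assume that \(\lambda_{1}=0\)
and that a torus~\(T\) of rank at least~\(2\) acts effectively on~\(X\).
As mentioned in the introduction, the method is that of \cite{Dessai},~\cite{DessaiWilking} and~\cite{Liu}.

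\subsection{Choice of a circle}
\label{sec:circle}

After tensoring \(L\) with a character we may assume \(a_{0}=0\).
The equivariant first Pontryagin class has the form~\((n+1)\xt^{2}+\mu\,\xt+\mu'\)
with~\(\mu\in H^{2}(BT)\) and~\(\mu'\in H^{4}(BT)\).
Since the rank is at least~\(2\), there is a circle in~\(T\) on which \(\mu\) vanishes.
We restrict the action to it. Then
\begin{equation}
  p_{1}^{S^{1}}(X)=(n+1)\,\xt^{2}+\nu\,t^{2}
\end{equation}
for some number~\(\nu\).
In the notation of Section~\ref{sec:index}, this means that
\begin{equation}
  \label{eq:p1-F}
  \sum_{i}e_{i}^{2}+\sum_{j}(f_{j}+w_{j}z)^{2}=(n+1)(x+a_{F}z)^{2}+\nu z^{2}
\end{equation}
on each fixed component~\(F\). Comparing coefficients of~\(z\), we find
\begin{equation}
  \label{eq:p1-coeff}
  \sum_{j}w_{j}f_{j}=(n+1)\,a_{F}\,x
  \qquad\text{and}\qquad
  \sum_{j}w_{j}^{2}=(n+1)\,a_{F}^{2}+\nu.
\end{equation}
The component with weight~\(0\) is not all of~\(X\), so \(\nu\) is a positive integer.

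\subsection{A vanishing theorem}
\label{sec:vanishing}

Let \(\sigma=\sigma_{\Gamma}\) be the Weierstrass sigma function of a lattice~\(\Gamma\subset\C\).
It is odd and entire, with simple zeros exactly at the points of~\(\Gamma\).
We recall three properties, see~\cite[Ch.~XX]{WhittakerWatson}.
First, \(\sigma_{\kappa\Gamma}(\kappa v)=\kappa\,\sigma_{\Gamma}(v)\) for~\(\kappa\in\C^{\times}\).
Second, there is a homomorphism~\(\eta\colon\Gamma\to\C\) such that
\begin{equation}
  \label{eq:sigma-period}
  \sigma(v+\omega)=\sigma(v)\,e^{\eta(\omega)(v+\omega/2)}
  \qquad\text{for~\(\omega\in2\Gamma\).}
\end{equation}
Third, if \(\Gamma=2\pi i(\Z+\Z\tau)\) with \(\tau\) in the upper half-plane and~\(q=e^{2\pi i\tau}\), then
\begin{equation}
  \label{eq:sigma-product}
  \sigma(v)=e^{\gamma v^{2}}\,s(v)\prod_{m\ge1}\frac{(1-q^{m}e^{v})(1-q^{m}e^{-v})}{(1-q^{m})^{2}}
\end{equation}
for some constant~\(\gamma\) depending on~\(\tau\).

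For complex numbers~\(c_{0}\),~\dots,~\(c_{n}\) with sum~\(0\) we define
\begin{equation}
  \label{eq:def-Theta}
  \Theta(z)=\sum_{F}\int_{F}\;\prod_{l=0}^{n}\sigma(x+a_{F}z+c_{l})
  \prod_{i}\frac{e_{i}}{\sigma(e_{i})}\prod_{j}\frac{1}{\sigma(f_{j}+w_{j}z)}.
\end{equation}
This is a meromorphic function of~\(z\). It can have a pole only where \(w_{j}z\in\Gamma\) for some normal weight~\(w_{j}\).

\begin{lemma}
  \label{thm:expansion}
  Let \(\Gamma=2\pi i(\Z+\Z\tau)\). Then
  \begin{equation*}
    \Theta(z)=e^{\gamma(c_{0}^{2}+\dots+c_{n}^{2}-\nu z^{2})}\sum_{m\ge0}\Theta_{m}(z)\,q^{m},
  \end{equation*}
  where each~\(\Theta_{m}\) is a Laurent polynomial in~\(e^{z/2}\) that does not depend on~\(\tau\), and
  \begin{equation*}
    \Theta_{0}(0)=\int_{X}e^{(n+1)x/2}\,\Ahat(X)\prod_{l=0}^{n}\bigl(1-e^{-c_{l}}e^{-x}\bigr).
  \end{equation*}
  The expansion is valid for~\(|q|\,e^{W|\RE z|}<1\), where \(W\) is the largest normal weight.
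  Moreover, \(\Theta\) has no pole on the imaginary axis.
\end{lemma}

\begin{proof}
  We insert \eqref{eq:sigma-product} into~\eqref{eq:def-Theta}.
  By~\eqref{eq:p1-F} and because \(\sum_{l} c_{l}=0\),
  the exponential factors combine to~\(e^{\gamma(c_{0}^{2}+\dots+c_{n}^{2}-\nu z^{2})}\) on every component.
  We also have
  \begin{equation}
    \prod_{l}s(\xt+c_{l})=e^{(n+1)\xt/2}\prod_{l}\bigl(1-e^{-c_{l}}e^{-\xt}\bigr).
  \end{equation}
  The infinite products expand into a power series in~\(q\) with constant term~\(1\).
  Its coefficients are complex linear combinations of equivariant Chern characters
  of tensor products of powers of~\(L\) and symmetric powers of~\(TX\otimes\C\).
  Hence each~\(\Theta_{m}\) is a linear combination of functions~\(\ind_{\xi}\),
  and the assertions about~\(\Theta_{m}\) and~\(\Theta_{0}(0)\) follow from Proposition~\ref{thm:index}.

  Let \(E(z)\) be a sufficiently high power of~\(\prod_{w=1}^{W}s(wz)\).
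  After removing the exponential factor, \(E\,\Theta\) is a holomorphic function of~\((z,q)\)
  on the domain~\(|q|\,e^{W|\RE z|}<1\).
  Its Taylor series~\(\sum_{m}E\,\Theta_{m}\,q^{m}\) converges locally uniformly there.
  At a point~\(z_{0}\) of the imaginary axis, each term vanishes at least to the same order as~\(E\), and hence so does the sum.
  Thus \(\Theta\) is holomorphic at~\(z_{0}\).
\end{proof}

\begin{proposition}
  \label{thm:vanishing}
  The function~\(\Theta\) vanishes identically, for all~\(\Gamma\) and all~\(c_{0}\),~\dots,~\(c_{n}\) with sum~\(0\).
\end{proposition}

\begin{proof}
  We first show that \(\Theta\) is entire.
  Multiplying \(\Gamma\),~\(z\) and all~\(c_{l}\) by~\(\kappa\in\C^{\times}\) multiplies \(\Theta\) by~\(\kappa\).
  Indeed, on a component of dimension~\(2d\) the first product in~\eqref{eq:def-Theta} contributes \(\kappa^{n+1}\),
  the last one~\(\kappa^{-(n-d)}\) and the integration~\(\kappa^{-d}\).
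  A pole~\(z_{0}\) would be a rational multiple of a primitive vector~\(\omega_{1}\in\Gamma\).
  Scaling by~\(2\pi i/\omega_{1}\) turns \(\Gamma\) into a lattice of the form~\(2\pi i(\Z+\Z\tau)\)
  and moves \(z_{0}\) to the imaginary axis, contrary to Lemma~\ref{thm:expansion}.

  Now replace \(z\) by~\(z+\omega\) with~\(\omega\in2\Gamma\).
  By~\eqref{eq:sigma-period} and because \(\sum_{l} c_{l}=0\), the integrand for~\(F\) is multiplied by the exponential of
  \begin{equation}
    \eta(\omega)\Bigl[(n+1)a_{F}x-\sum_{j}w_{j}f_{j}+\Bigl((n+1)a_{F}^{2}-\sum_{j}w_{j}^{2}\Bigr)\Bigl(z+\frac\omega2\Bigr)\Bigr].
  \end{equation}
  According to~\eqref{eq:p1-coeff}, this is~\(-\nu\,\eta(\omega)(z+\omega/2)\) for all~\(F\).
  The entire function~\(\Theta(z)\,\sigma(z)^{\nu}\) therefore is periodic with respect to~\(2\Gamma\), hence constant.
  It vanishes at the origin since \(\nu>0\).
\end{proof}

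\begin{proof}[Proof of Proposition~\ref{thm:higher}]
  By Lemma~\ref{thm:expansion} and Proposition~\ref{thm:vanishing} we have \(\Theta_{0}(0)=0\) whenever \(\sum_{l} c_{l}=0\).
  Every polynomial of the form
  \begin{equation}
    1+\beta_{1}v+\dots+\beta_{n}v^{n}+(-v)^{n+1}
    \qquad(\beta_{1},\dots,\beta_{n}\in\C)
  \end{equation}
  can be written as~\(\prod_{l}(1-e^{-c_{l}}v)\) with~\(\sum_{l} c_{l}=0\).
  Since \(e^{-x}=1-u\), it follows that
  \begin{equation}
    \int_{X}e^{(n+1)x/2}\,\Ahat(X)\,(1-u)^{k}=0
    \qquad\text{for~\(1\le k\le n\).}
  \end{equation}
  By Lemma~\ref{thm:residue}, the coefficient of~\(u^{n}\) in~\(gf\) then vanishes for every polynomial~\(f\) in~\(u\) of degree less than~\(n\).
  Hence \(g=1\), which means that the Pontryagin class of~\(X\) is standard.
\end{proof}

\subsection{Proof of the main results}

Theorem~\ref{thm:main} follows from Propositions~\ref{thm:p1} and~\ref{thm:higher}, applied to a maximal torus.

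\begin{proof}[Proof of Corollary~\ref{cor:main}]
  By the classification of simple Lie algebras, a compact Lie group of rank~\(r\) has dimension at most~\(4r^{2}\).
  Applying Theorem~\ref{thm:main} to the identity component gives the first part.
  For the second we recall that a closed simply connected smooth manifold of dimension at least~\(5\)
  is determined up to finitely many diffeomorphism types by its homotopy type and its rational Pontryagin classes,
  see~\cite[Sec.~13]{Sullivan}.
\end{proof}

The following two examples show that neither the congruences nor the growth estimate can be left out of the argument.

\begin{example}
  For odd~\(n\ge3\), the smooth quadric in~\(\CP^{n+1}\) has the rational cohomology ring of~\(\CP^{n}\),
  generated by the hyperplane class~\(x\).
  The group~\(SO(n+2)\), of rank~\((n+1)/2\), acts effectively on it.
  Its Pontryagin class is~\((1+x^{2})^{n+2}/(1+4x^{2})\).
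  So Theorem~\ref{thm:main} fails for manifolds that are projective spaces only rationally,
  although the numbers~\(\lambda_{k}=4^{k}-1\) satisfy the bound from Proposition~\ref{thm:growth}.
\end{example}

\begin{example}
  Consider the virtual bundle~\(T\CP^{n}+L^{2}+L^{3}-L-L^{6}\) over~\(\CP^{n}\) in place of a tangent bundle. It gives
  \begin{equation}
    \lambda_{k}=6^{2k}+1-2^{2k}-3^{2k}
    \qquad\text{and}\qquad
    g=\frac{s(6x)\,s(x)}{s(2x)\,s(3x)}=1+y.
  \end{equation}
  The numbers~\(\ell_{j}=(-1)^{j-1}\) satisfy all conclusions of Proposition~\ref{thm:congruence}, but \(\lambda_{1}=24\).
  Thus the argument of Section~\ref{sec:first} would break down
  if the base~\(4/\log3\) in Proposition~\ref{thm:growth} were replaced by~\(6\).
\end{example}

\end{document}
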